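\documentclass[letterpaper,11pt,oneside,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\e}{\epsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathbf{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\la}{\lambda}
\newcommand{\ps}{\mathsf{p}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\kernel}{\mathsf{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\renewcommand{\leq}{\leqslant}
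\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremintro}{Theorem}
\renewcommand*{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Half-line open ASEP and the half-space Airy process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the asymmetric simple exclusion process (ASEP) on a half-line, fed by a reservoir and initially empty. For every asymmetry, and for all boundary rates in the maximal current phase or in the critical window, we prove that the height function at time $\tau$, rescaled by $\tau^{2/3}$ in space and $\tau^{1/3}$ in height, converges as a process to the half-space Airy process. Outside the totally asymmetric case, only the limit at the origin was known. We also prove finite-dimensional convergence for the stochastic six-vertex model in a half-quadrant.

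The proof rests on a new multipoint formula for half-space Hall-Littlewood processes. It is the Fredholm Pfaffian series of a Pfaffian Schur process with one extra factor in each integrand. This factor is the exponential of a quadratic expression whose leading part has nonpositive real part on the unit circle, and this makes the series summable uniformly in the scaling limit.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A driven particle system in the Kardar-Parisi-Zhang (KPZ) class fluctuates at time $\tau$ on the scale $\tau^{1/3}$ and decorrelates over distances of order $\tau^{2/3}$. A reservoir therefore creates a boundary layer of width $\tau^{2/3}$, in which the statistics differ from those on the full line. The height profile in this layer is expected to have a universal limit, the half-space Airy process. This process depends on one boundary parameter and interpolates between GOE or GSE statistics at the boundary and GUE statistics far from it.

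For zero-temperature models, such as last passage percolation and the totally asymmetric exclusion process (TASEP), this picture is established. The laws at the boundary were found in \cite{BR01} and the multipoint laws in \cite{SI04,BBCS18}. The corresponding line ensembles were constructed in \cite{DY25,DSY26}, and the space-time limits in \cite{Zha24,DZ26}.

At positive temperature much less is known. Barraquand, Borodin, Corwin and Wheeler \cite{BBCW18} proved that the current at the origin in half-line ASEP has GOE fluctuations for one choice of critical boundary rates. Imamura, Mucconi and Sasamoto's method \cite{IMS22} gave the boundary phase transition for the log-gamma polymer and the KPZ equation, and He \cite{He24} proved it for ASEP and the six-vertex model with two boundary parameters. Each of these theorems concerns a single point lying on the boundary, because the identities that lead to a Fredholm Pfaffian are known only there. Elsewhere in the boundary layer one has integral formulas \cite{BBC20,BC24} and, for the log-gamma polymer, tightness \cite{BCD23}, but the limit has not been identified. On the full line, process limits for ASEP can be obtained \cite{ACH24} from a characterization of the Airy line ensemble \cite{AH23}. A half-space version of that characterization is posed as a problem in \cite{DY25,DDY26}.

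In this paper we prove that half-line ASEP converges to the half-space Airy process (Theorem \ref{th:A}), and we prove the same for the six-vertex model in the sense of finite-dimensional distributions (Theorem \ref{th:B}). To our knowledge these are the first such results for a positive-temperature model, and even the one-point limits away from the origin are new.

There are two ingredients. The first is an operator, diagonal in the Hall-Littlewood basis, whose eigenvalue is a smoothed indicator of the event $\ell(\la)\leq L$ (Proposition \ref{prop:operator}). This smoothing is the random shift that Imamura, Mucciconi and Sasamoto \cite{IMS21,IMS22} use to compare $q$-Whittaker measures with periodic and free boundary Schur measures; see also \cite{He24}, and \cite{HW23} for related torus integrals. We iterate the operator, in the way Macdonald operators are iterated in \cite{BCGS16,Dim20}, and obtain a series for joint distributions (Proposition \ref{prop:series}).

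Series of this kind contain a cross term that couples all pairs of integration variables. With $k$ variables it can be as large as $e^{Ck^2}$, which is a known obstacle to asymptotics \cite{BBC20}. In full space, Dimitrov \cite{Dim20} overcame it for two points and a restricted range of parameters. Our second ingredient is a sign property of the cross term that arises here. On contours within $O(\e)$ of the unit circle it grows at most like $e^{C\e^2k^2+Ck}$ (Lemma \ref{lem:cross}), while the Cauchy determinants in the same integrand decay like $e^{-\delta\e k^2}$ (Lemma \ref{lem:cauchy}). The boundary layer corresponds to $\e$ of order $\tau^{-1/3}$, so the decay wins.

\subsection*{Open ASEP in the boundary layer}
Fix $t\in[0,1)$. Particles on $\Z_{>0}$ jump right at rate $1$ and left at rate $t$, subject to exclusion. A particle is created at site $1$ at rate $\alpha>0$ if that site is empty, and a particle at site $1$ is removed at rate $\gamma\geq0$. The system starts empty, and $N(x,\tau)$ denotes the number of particles strictly to the right of $x\in\Z_{\geq0}$ at time $\tau$. The density $\varrho\in(0,1]$ imposed by the reservoir is the smallest root of
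\begin{equation}\label{eq:rho}
\alpha(1-\varrho)-\gamma\varrho=(1-t)\varrho(1-\varrho).
\end{equation}
Define the rescaled height function by
\begin{equation}\label{eq:HT}
\cH_T(u)=\frac{\frac T4-\frac x2-N\big(x,\frac{T}{1-t}\big)}{2^{-4/3}T^{1/3}}\qquad\text{when } x=2^{1/3}T^{2/3}u\in\Z_{\geq0},
\end{equation}
and by linear interpolation for other $u\geq0$. For $\varpi\in\R\cup\{+\infty\}$, let $\mathcal A^{\varpi}$ be the half-space Airy process (Definition \ref{def:airy}).

\begin{theoremintro}[Theorem \ref{th:ASEP}]\label{th:A}
Fix $t\in[0,1)$. Let $\alpha>0$ and $\gamma\geq0$ be bounded functions of $T$ such that
\begin{equation}\label{eq:window}
2^{2/3}T^{1/3}\big(\varrho-\tfrac12\big)\xrightarrow[T\to\infty]{}\varpi\in\R\cup\{+\infty\}.
\end{equation}
Then $\cH_T(u)$ converges in distribution to $\mathcal A^\varpi(u)-u^2$, for the topology of uniform convergence on compact subsets of $[0,\infty)$.
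\end{theoremintro}

Fixed rates with $\varrho=1/2$ give $\varpi=0$, and fixed rates with $\varrho>1/2$ give $\varpi=\infty$. Theorem A of \cite{BBCW18} is the marginal at $u=0$ for $\alpha=1/2$, $\gamma=t/2$. The GOE, GSE and crossover limits of \cite{He24} are the marginals at $u=0$ for general rates. We do not use those limit theorems. From \cite{He24} we need only the matching between the six-vertex model and Hall-Littlewood processes.

\subsection*{The six-vertex model near the diagonal}
We derive the finite-dimensional part of Theorem \ref{th:A} from the stochastic six-vertex model in a half-quadrant (Definition \ref{def:6v}). It has a spectral parameter $a$, boundary parameters $c,d$, and a height function $\hh$. Our result is uniform as $a\to1$, which is the regime that produces ASEP.

\begin{theoremintro}[Theorem \ref{th:6v}]\label{th:B}
Fix $t\in[0,1)$, $a_0,d_0\in(0,1)$ and $0\leq u_1<\dots<u_r$. Along a sequence $n\to\infty$, let $a\in[a_0,1)$, $c\geq0$, $d\in[0,d_0]$ and $x_1,\dots,x_r\in\Z_{\geq0}$ depend on $n$ in such a way that the vertex weights are probabilities and
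\begin{equation}\label{eq:scaling}
\e:=\frac{1+a}{(a(1-a)n)^{1/3}}\to0,\qquad -\frac{\log c}{\e}\to\varpi\in\R\cup\{+\infty\},\qquad \frac{a\,\e^2x_j}{2(1+a)^2}\to u_j .
\end{equation}
Then
\begin{equation}\label{eq:6vlimit}
\left(\e\Big(\hh(n-x_j,n)-\frac{a(2n-x_j)}{1+a}\Big)\right)_{j=1}^r\Longrightarrow\big(\mathcal A^\varpi(u_j)-u_j^2\big)_{j=1}^r .
\end{equation}
\end{theoremintro}

\begin{remark}
We do not treat other initial conditions, macroscopic distances from the boundary, or fixed $\varrho<1/2$. In the last case the fluctuations at the origin are Gaussian of order $T^{1/2}$, as shown in \cite{He24} for $\gamma<\alpha$.
\end{remark}

\subsection*{Outline of the paper}
Section \ref{sec:HL} constructs the operator. Section \ref{sec:formulas} derives the multipoint formula as an identity of formal power series, bounds its integrand and moves its contours. In Section \ref{sec:6v} it becomes a convergent formula for the six-vertex model. Section \ref{sec:fluct} proves Theorem \ref{th:B}, and Section \ref{sec:ASEP} proves Theorem \ref{th:A}.

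\section{Half-space Hall-Littlewood processes}\label{sec:HL}

\subsection{Definition}
We follow \cite[Chapter III]{Mac95}. Let $P_{\la/\mu}$ and $Q_{\la/\mu}$ be the Hall-Littlewood functions with parameter $t$, let $\ell(\la)$ be the length of $\la$, and let $\ps_m$ be the power sums. The Cauchy identity reads
$$\Pi(X;Y):=\sum_\la P_\la(X)Q_\la(Y)=\exp\sum_{m\geq1}\frac{1-t^m}{m}\ps_m(X)\ps_m(Y).$$
Fix $c\geq0$ and $d\in[0,1)$. For an alphabet $X=(\xi_1,\xi_2,\dots)$ put
$$\Phi(X)=\prod_i\frac{(1+c\xi_i)(1-d\xi_i)}{1-\xi_i^2}\prod_{i<j}\frac{1-t\xi_i\xi_j}{1-\xi_i\xi_j},$$
or equivalently
\begin{equation}\label{eq:logPhi}
\log\Phi=\sum_{m\geq1}\frac1m\Big(\frac{1-t^m}{2}\ps_m^2+\frac{1+t^m}{2}\ps_{2m}-\big((-c)^m+d^m\big)\ps_m\Big).
\end{equation}
Define $h_\la\in\Z[t,c,d]$ by $\Phi=\sum_\la h_\la P_\la$. We will not need the explicit form of these coefficients.

\begin{definition}[\cite{BBCW18,He24}]\label{def:HL}
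The \emph{half-space Hall-Littlewood process} gives to a sequence $\varnothing=\la^{(0)}\subset\la^{(1)}\subset\dots\subset\la^{(n)}$ the weight
$$\frac{h_{\la^{(n)}}}{\Phi(a,\dots,a)}\prod_{i=1}^nP_{\la^{(i)}/\la^{(i-1)}}(a),$$
where $a$ is repeated $n$ times in $\Phi$. We regard the weights as formal power series in $t$ and $a$, so their signs play no role. They sum to $1$, and we write $\EE^{\rm HL}$ for the corresponding expectation.
\end{definition}

\subsection{An operator that detects the length}
For $l\in\Z$ put
\begin{equation}\label{eq:phi}
\phi(l)=(t^{l+1};t)_\infty=\frac{(t;t)_\infty}{(t;t)_l}\ \text{ if } l\geq0,\qquad \phi(l)=0\ \text{ if }l<0.
\end{equation}
For $t\in[0,1)$ this is the distribution function of a random variable $\chi\in\Z_{\geq0}$. In this subsection $t$ is a formal variable, and we set $\theta_m=t^m/(1-t^m)$.

For $k,L\geq0$ and a Laurent polynomial $G$ in $z_1,\dots,z_k,w_1,\dots,w_k$, let
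$$\cJ_{k,L}[G]=\frac{(-1)^k}{k!^2}\oint\det\Big[\frac1{w_p-z_q}\Big]^2\,G\ \prod_{p=1}^k\Big(\frac{z_p}{w_p}\Big)^L\frac{\dd z_p\,\dd w_p}{(2\pi\I)^2}.$$
The determinant is $k\times k$, and the contours are positively oriented circles about $0$ with $|z_q|<|w_p|$. We apply $\cJ_{k,L}$ to formal series coefficient by coefficient. The squared determinant is homogeneous of degree $-2k$, and as a power series in $z$ it is divisible by $\prod_{p<q}(z_p-z_q)^2$. Hence $\cJ_{k,L}$ vanishes on a monomial unless its total degree is $0$ and its degree in $z$ is at most $-k^2$.

For $m\in\Z$ let $S_m=\sum_p(w_p^m-z_p^m)$. For a symmetric function $f$, let $f(X\ominus S)$ be the result of substituting $\ps_m(X)-S_m/(1-t^m)$ for $\ps_m(X)$, for all $m\geq1$. Define
\begin{equation}\label{eq:defO}
(\cO_{k,L}f)(X)=\cJ_{k,L}\bigg[\exp\Big(\sum_{m\geq1}\frac{(\ps_m(X)-\theta_mS_m)S_{-m}}{m}\Big)f(X\ominus S)\bigg].
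\end{equation}
This operator preserves the degree of $f$. Each factor $z_p^{-m}$ in \eqref{eq:defO} comes with $\ps_m(X)$ or with $t^m$. Therefore
\begin{equation}\label{eq:adic}
\cO_{k,L}f=O\big(t^{k^2-D}\big)\quad\text{if $f$ has degree at most $D$},
\end{equation}
and $\cO_L=\sum_{k\geq0}\cO_{k,L}$ is well defined over $\C[[t]]$.

\begin{proposition}\label{prop:operator}
For every $L\geq0$ and every partition $\la$, we have $\cO_LP_\la=\phi(L-\ell(\la))P_\la$.
\end{proposition}

\begin{proof}
Let $A_m,B_m$ be formal variables and let $\dd y$ be the Haar probability measure on the torus $\mathbb T^L$. Consider the Toeplitz determinant
$$\mathsf T_L(A,B)=\frac1{L!}\int_{\mathbb T^L}\prod_{i\neq j}(1-y_i/y_j)\exp\Big(\sum_{m\geq1}\frac{A_m\ps_m(y)+B_m\ps_m(\bar y)}{m}\Big)\dd y .$$
We compute $\mathcal D\,\mathsf T_L$ in two ways, where $\mathcal D=\exp\big(\sum_mmt^m\partial_{A_m}\partial_{B_m}\big)$, and then substitute
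\begin{equation}\label{eq:AB}
A_m=(1-t^m)\ps_m(X),\qquad B_m=(1-t^m)\ps_m(Y).
\end{equation}

First, $\mathcal D$ multiplies the integrand by $\prod_{i,j}(1-ty_i/y_j)^{-1}$, and \eqref{eq:AB} turns the exponential into $\Pi(X;y)\Pi(Y;\bar y)$. The orthogonality of Hall-Littlewood polynomials \cite[Section VI.9, with $q=0$]{Mac95} states that
$$\frac1{L!}\int_{\mathbb T^L}\frac{\prod_{i\neq j}(1-y_i/y_j)}{\prod_{i,j}(1-ty_i/y_j)}Q_\la(y)P_\mu(\bar y)\,\dd y=\frac{\one_{\la=\mu}}{(t;t)_{L-\ell(\la)}}\qquad\text{for }\ell(\la),\ell(\mu)\leq L.$$
Thus
\begin{equation}\label{eq:way1}
(t;t)_\infty\,\mathcal D\,\mathsf T_L=\sum_\la\phi(L-\ell(\la))P_\la(X)Q_\la(Y).
\end{equation}

Second, the Geronimo-Case-Borodin-Okounkov formula \cite{GC79,BO00} states that
$$\mathsf T_L=e^{\sum_mA_mB_m/m}\det(1-K)_{\ell^2(\Z_{\geq L})},\qquad K(i,j)=\oint\!\!\oint_{|z|<|w|}\frac{g(w)}{g(z)}\,\frac{z^jw^{-i-1}}{w-z}\,\frac{\dd z\,\dd w}{(2\pi\I)^2},$$
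where $g(w)=\exp\sum_m(A_mw^{-m}-B_mw^m)/m$. In the $k$-th term of the Fredholm expansion, the sum over the indices produces $\det[1/(w_p-z_q)]\prod_p(z_p/w_p)^L/(w_p-z_p)$. Symmetrizing in the $w_p$ gives
$$\mathsf T_L=\sum_{k\geq0}\cJ_{k,L}\Big[\exp\sum_{m\geq1}\frac{A_mB_m+A_mS_{-m}-B_mS_m}{m}\Big].$$
From $e^{s\partial_A\partial_B}e^{AB}=(1-s)^{-1}e^{AB/(1-s)}$, by shifting and rescaling $A$ and $B$, we get
$$e^{ms\,\partial_A\partial_B}\exp\frac{AB+A\xi+B\eta}{m}=\frac1{1-s}\exp\frac{AB+A\xi+B\eta+s\,\xi\eta}{m(1-s)}.$$
Apply this for each $m$ with $s=t^m$, $\xi=S_{-m}$, $\eta=-S_m$, and substitute \eqref{eq:AB}:
\begin{equation}\label{eq:way2}
(t;t)_\infty\,\mathcal D\,\mathsf T_L=\Pi(X;Y)\sum_{k\geq0}\cJ_{k,L}\Big[\exp\sum_{m\geq1}\frac{\ps_m(X)S_{-m}-\ps_m(Y)S_m-\theta_mS_mS_{-m}}{m}\Big].
\end{equation}
Since $\Pi(X;Y)\exp(-\sum_m\ps_m(Y)S_m/m)=\Pi(X\ominus S;Y)$, the right side of \eqref{eq:way2} equals $\sum_\la(\cO_LP_\la)(X)Q_\la(Y)$. Comparing coefficients of $Q_\la(Y)$ with \eqref{eq:way1} finishes the proof.
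\end{proof}

\section{Multipoint Pfaffian formulas}\label{sec:formulas}

\subsection{A formal series}
Fix integers $0\leq x_1<\dots<x_r\leq n$ and $L_1,\dots,L_r\geq0$. For $\bk=(k_1,\dots,k_r)\in\Z_{\geq0}^r$ let $k=\sum_jk_j$, and split $\{1,\dots,k\}$ into consecutive blocks $\Lambda_1,\dots,\Lambda_r$ of sizes $k_1,\dots,k_r$. If $p\in\Lambda_j$, we say that $z_p$ and $w_p$ have \emph{level} $j(p)=j$. Put
$$S^j_m=\sum_{p\in\Lambda_j}(w_p^m-z_p^m),\qquad S_m=\sum_{j=1}^rS_m^j,\qquad U_m=\tfrac12S_m^2-\tfrac12S_{2m}+\big((-c)^m+d^m\big)S_m .$$
The \emph{cross term} is
\begin{equation}\label{eq:cross}
\cT=\exp\sum_{m\geq1}\frac{\theta_m}{m}\Big(U_m-\sum_{1\leq i\leq j\leq r}S^i_{-m}S^j_m\Big).
\end{equation}
Finally let
\begin{equation}\label{eq:F}
F_j(z)=(1+a)^{x_j}(-z)^{L_j}\frac{(1-a/z)^{n-x_j}}{(1-az)^n},\qquad f_j(z)=F_j(z)(1+cz)(1-dz),
\end{equation}
so that $F_j(-1)=1$, and write $(y_1,\dots,y_{2k})=(z_1,1/w_1,\dots,z_k,1/w_k)$. Define $I_{\mathbf 0}=1$ and
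\begin{equation}\label{eq:Ik}
I_\bk=\frac1{\prod_jk_j!^2}\oint\Pf\Big[\frac{y_p-y_q}{1-y_py_q}\Big]_{p,q=1}^{2k}\ \cT\ \prod_{j=1}^r\det\Big[\frac1{w_p-z_q}\Big]_{p,q\in\Lambda_j}\prod_{p=1}^k\frac{f_{j(p)}(z_p)}{(1-z_p^2)f_{j(p)}(w_p)}\frac{\dd z_p\,\dd w_p}{(2\pi\I)^2}.
\end{equation}
The variables $w_p$ and $z_p$ of level $j$ run over circles about $0$ of radii $\mathsf r_j$ and $\mathsf r_j'$ respectively, with
$$\min(1,1/c)>\mathsf r_1>\mathsf r_1'>\mathsf r_2>\dots>\mathsf r_r>\mathsf r_r'>0.$$
Each $I_\bk$ is holomorphic in $(t,a)$ near $(0,0)$.

\begin{proposition}\label{prop:series}
As formal power series in $t$ and $a$,
$$\EE^{\rm HL}\bigg[\prod_{j=1}^r\phi\big(L_j-\ell(\la^{(n-x_j)})\big)\bigg]=\sum_{\bk}I_\bk ,$$
and each coefficient on the right receives contributions from finitely many $\bk$.
\end{proposition}

\begin{proof}
Take independent alphabets $Y_0,\dots,Y_r$ and set $X_j=Y_j\cup\dots\cup Y_r$. Let $\cO^j$ be the operator $\cO_{L_j}$ acting on symmetric functions of $X_j$, with $Y_0,\dots,Y_{j-1}$ as parameters. The branching rule and Proposition \ref{prop:operator}, used alternately, give
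$$\cO^r\cdots\cO^1\Phi(X_0)=\sum_{\mu^0,\dots,\mu^r}h_{\mu^0}P_{\mu^0/\mu^1}(Y_0)\cdots P_{\mu^{r-1}/\mu^r}(Y_{r-1})P_{\mu^r}(Y_r)\prod_{j=1}^r\phi(L_j-\ell(\mu^j)).$$
Specialize $X_0$ to $n$ copies of $a$, and $X_j$ to $n-x_j$ copies. After division by $\Phi(X_0)$, the right side is the required expectation.

On the left side expand each $\cO^j$ as $\sum_{k_j}\cO_{k_j,L_j}$. By \eqref{eq:adic}, finitely many $\bk$ contribute to each coefficient. The operator of level $j$ subtracts $(1+\theta_m)S_m^j$ from $\ps_m(X_i)$ for every $i\leq j$. Moreover \eqref{eq:logPhi} gives
$$\frac{\Phi(X_0\ominus S)}{\Phi(X_0)}=\exp\sum_{m\geq1}\frac{-\ps_m(X_0)S_m+(1+\theta_m)U_m}{m}.$$
So the term indexed by $\bk$ is obtained by applying $\cJ_{k_1,L_1},\dots,\cJ_{k_r,L_r}$, in this order, to
\begin{equation}\label{eq:bigexp}
\cT\,\exp\sum_{m\geq1}\frac1m\Big(\sum_j(n-x_j)a^mS^j_{-m}-na^mS_m-\sum_{i<j}S^i_{-m}S^j_m+U_m\Big).
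\end{equation}
For small $t$ and $a$ all these series converge absolutely and uniformly on the nested circles, so we may evaluate the functionals by integrating there.

The terms of \eqref{eq:bigexp} that contain $a$, together with the powers $(z_p/w_p)^{L_j}$, give the product of the ratios $F_{j(p)}(z_p)/F_{j(p)}(w_p)$. The terms with $i<j$ give
$$\prod_{j(p)<j(q)}\frac{(w_p-w_q)(z_q-z_p)}{(w_p-z_q)(w_q-z_p)}.$$
By Cauchy's formula, this product joins one determinant from each level into the $k\times k$ determinant $\det[1/(w_p-z_q)]$. The terms $U_m$ give
$$\frac{\prod_{p,q}(1-z_pw_q)}{\prod_{p<q}(1-z_pz_q)(1-w_pw_q)}\ \prod_p\frac{(1+cz_p)(1-dz_p)}{(1-z_p^2)(1+cw_p)(1-dw_p)}.$$
Finally, Schur's Pfaffian identity reads
$$\Pf\Big[\frac{y_p-y_q}{1-y_py_q}\Big]=\prod_{p<q}\frac{y_p-y_q}{1-y_py_q}=(-1)^k\det\Big[\frac1{w_p-z_q}\Big]_{p,q=1}^k\frac{\prod_{p,q}(1-z_pw_q)}{\prod_{p<q}(1-z_pz_q)(1-w_pw_q)}.$$
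Collecting the factors yields \eqref{eq:Ik}.
\end{proof}

\subsection{Control of the cross term}\label{sec:control}
Fix $t\in[0,1)$, $d_0\in(0,1)$ and $R\geq1$, and assume $d\leq d_0$. Let $\e>0$ be small enough in terms of $t,d_0,R,r$. In this subsection $C$ denotes constants depending only on these four numbers. Write $c=e^{-\e v}$. We assume that one of the following holds:
\begin{equation}\label{eq:cases}
|v|\leq R-1\quad\text{(critical case)},\qquad\qquad 2R\leq v\leq+\infty\quad\text{(pinned case)}.
\end{equation}
We use the coordinates $z=-e^{-\e Z}$ and $w=-e^{-\e W}$, with imaginary parts in $[-\pi/\e,\pi/\e]$, and we write $F_j(Z)$ for $F_j(z)$, and so on. Call a configuration of the variables \emph{admissible} if
\begin{equation}\label{eq:admissible}
\Real Z_p=R+2j(p),\qquad -R\leq\Real W_p\leq R+2j(p)-1\qquad\text{for all }p.
\end{equation}

\begin{lemma}\label{lem:cross}
For admissible configurations, $|\cT|\leq\exp(C\e^2k^2+Ck)$. The same bound holds if $t$ is replaced in \eqref{eq:cross} by any complex number within distance $\e^2$ of $[0,t]$.
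\end{lemma}

\begin{proof}
The quadratic part of the bracket in \eqref{eq:cross} is $\mathcal Q_m=\frac12S_m^2-\sum_{i\leq j}S^i_{-m}S^j_m$. If all the variables were on the unit circle, we would have $S^i_{-m}=\overline{S^i_m}$, and
\begin{equation}\label{eq:negative}
\Real\Big(\tfrac12S_m^2-\sum_{i\leq j}\overline{S^i_m}S^j_m\Big)=\tfrac12\Real S_m^2-\tfrac12|S_m|^2-\tfrac12\sum_j|S_m^j|^2\leq-\tfrac12\sum_j|S^j_m|^2 .
\end{equation}
The inequality \eqref{eq:negative} holds for any complex numbers $S_m^j$ with sum $S_m$. Let $R'=R+2r$. Each variable $z$ or $w$ satisfies $|z^{-m}-\bar z^m|\leq2\sinh(mR'\e)$, so
$$\sum_i\big|S^i_{-m}-\overline{S^i_m}\big|\leq\Delta_m:=4kmR'\e\,e^{mR'\e}.$$
Hence
$$\Real\mathcal Q_m\leq\sum_j\Big(-\tfrac12|S_m^j|^2+\Delta_m|S_m^j|\Big)\leq\tfrac r2\Delta_m^2 .$$
The linear part of the bracket has modulus at most $5ke^{2mR'\e}$. For a real parameter in $[0,t]$ we have $0\leq\theta_m\leq t^m/(1-t)$, and summing over $m$ proves the bound. Moving the parameter by at most $\e^2$ changes $\theta_m$ by at most $C\e^2m(\frac{1+t}2)^m$. The bracket has modulus at most $Ck^2e^{2mR'\e}$, so $\log\cT$ changes by at most $C\e^2k^2$.
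\end{proof}

Put $\br Z=1+|1+z|/\e$, which is comparable to $1+|\Imag Z|$ when $|\Real Z|\leq R+2r$, and let
$$D_j=\det\Big[\frac{\e w_p}{w_p-z_q}\Big]_{p,q\in\Lambda_j}.$$

\begin{lemma}\label{lem:cauchy}
For admissible configurations and $k_j\geq1$,
$$|D_j|\leq C^{k_j}e^{-\e k_j^2/4}\qquad\text{and}\qquad |D_j|\leq C^{k_j}k_j^{k_j/2}\max_{p\in\Lambda_j}\br{W_p}\prod_{p\in\Lambda_j}\frac{\br{Z_p}^2}{\br{W_p}^2}.$$
\end{lemma}

\begin{proof}
With $\mathsf r=e^{-\e(R+2j-1/2)}$, write
$$\frac{\e w}{w-z}=\sum_{l\geq0}\sqrt\e\,\Big(\frac{e^{\e/4}\mathsf r}{w}\Big)^l\cdot e^{-\e l/2}\cdot\sqrt\e\,\Big(\frac{e^{\e/4}z}{\mathsf r}\Big)^l .$$
Both ratios have modulus at most $e^{-\e/4}$, so the first and last factors have $\ell^2$ norm at most $C$. In the Cauchy-Binet expansion of $D_j$, the middle factors contribute at most $e^{-\e k_j(k_j-1)/4}$, because the $k_j$ values of $l$ are distinct. The Cauchy-Schwarz inequality and Hadamard's inequality for Gram determinants bound the remaining sum by $C^{k_j}$. This is the first estimate.

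Within one level $|w-z|\geq\e/C$. Therefore $\br W\leq\br Z+|w-z|/\e\leq C\br Z|w-z|/\e$, that is, $\e/|w-z|\leq C\br Z/\br W$. Let $z_*=-e^{-\e(R+2j)}$ and decompose
$$\frac{\e w}{w-z}=\frac{\e w}{w-z_*}+\frac{\e w(z-z_*)}{(w-z)(w-z_*)}.$$
The first term is at most $C/\br W$ in modulus and does not depend on $z$. The second is at most $C\br Z^2/\br W^2$. Expand $D_j$ linearly in each row. Two rows made of the first term are proportional, so at most $k_j+1$ determinants survive. In each of them, extract the powers of $\br{W_p}$ from the rows and $\br{Z_q}^2$ from the columns, and apply Hadamard's inequality. This gives the second estimate.
\end{proof}

Take the first estimate to the power $1/4$ and the second to the power $3/4$. Since $\sum_jk_j^2\geq k^2/r$, this gains a factor $e^{-\e k^2/(16r)}$, which for small $\e$ absorbs the factor $e^{C\e^2k^2}$ of Lemma \ref{lem:cross}. Consequently, for every partition $\pi$ of the $2k$ variables into pairs,
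\begin{equation}\label{eq:master}
\Big|\cT\prod_{j=1}^rD_j\Big|\leq C^kk^{3k/8}\prod_{\{V,V'\}\in\pi}\omega(V,V'),
\end{equation}
where
$$\omega(V,V')=\begin{cases}\max(\br V,\br{V'})^{3/4}\,(\br V\br{V'})^{-3/2}&\text{if $V,V'$ are $W$-variables of the same level},\\ (\br V\br{V'})^{3/2}&\text{otherwise}.\end{cases}$$

\subsection{Moving the contours}
Let $\sh(Z)=\frac2\e\sinh\frac{\e Z}2$. Multiplying $f_j$ by a constant does not change $I_\bk$, so from now on we take
$$f_j=b_\e F_j,\qquad b_\e(Z)=\frac{(1+cz)(1-dz)}{(1+d)\beta},\qquad\beta=\begin{cases}\e&\text{in the critical case},\\1-c&\text{in the pinned case}.\end{cases}$$
We write $\int_{(\sigma)}$ for $\frac1{2\pi\I}$ times the upward integral over $\sigma+\I[-\pi/\e,\pi/\e]$. Then $\oint\dd z/(2\pi\I)$ becomes $\int_{(\sigma)}\e z\,\dd Z$, and $\e z/(1-z^2)=-1/\sh(2Z)$. With $(Y_1,\dots,Y_{2k})=(Z_1,-W_1,\dots,Z_k,-W_k)$, formula \eqref{eq:Ik} becomes
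\begin{equation}\label{eq:Iklog}
I_\bk=\frac{(-1)^k}{\prod_jk_j!^2}\int\Pf\Big[\frac{\sh(Y_p-Y_q)}{\sh(Y_p+Y_q)}\Big]\ \cT\prod_{j=1}^rD_j\prod_{p=1}^k\frac{f_{j(p)}(Z_p)\,\dd Z_p\,\dd W_p}{\sh(2Z_p)f_{j(p)}(W_p)},
\end{equation}
where we choose the contours $\Real Z_p=R+2j(p)$ and $\Real W_p=R+2j(p)-1$.

We next define complex measures in two variables, of levels $i$ and $j$, by their action on a test function $G$. In the critical case let $\psi(W)=\sh(W+v)/b_\e(W)=(1+d)e^{\e(W+v)/2}/(1+de^{-\e W})$. Terms in braces are present only in the critical case.
\begin{align*}
\mu^{11}_{ij}[G]={}&\int_{(R+2i)}\dd Z\int_{(R+2j)}\dd Z'\,\frac{\sh(Z-Z')}{\sh(Z+Z')}\frac{f_i(Z)f_j(Z')}{\sh(2Z)\sh(2Z')}G(Z,Z'),\\[4pt]
\mu^{12}_{ij}[G]={}&\int_{(R+2i)}\dd Z\int_{(-R)}\dd W\,\frac{\sh(Z+W)}{\sh(2Z)\sh(Z-W)}\frac{f_i(Z)}{f_j(W)}G(Z,W)\\
&-\one_{i<j}\int_{(R+2i)}\frac{F_i(Z)}{F_j(Z)}G(Z,Z)\,\dd Z\\
&+\bigg\{\frac{\psi(-v)}{F_j(-v)}\int_{(R+2i)}\frac{\sh(Z-v)F_i(Z)}{\sh(2Z)\psi(Z)}G(Z,-v)\,\dd Z\bigg\},\\[4pt]
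\mu^{22}_{ij}[G]={}&\int_{(-R)}\dd W\int_{(-R)}\dd W'\,\frac{\sh(W-W')}{\sh(W+W')}\frac{G(W,W')}{f_i(W)f_j(W')}+\int_{(-R)}\frac{\sh(2W)\,G(W,-W)}{f_i(W)f_j(-W)}\dd W\\
&+\bigg\{\int_{(-R)}\frac{\psi(-v)\psi(W)}{\sh(W-v)}\Big(\frac{G(W,-v)}{F_i(W)F_j(-v)}-\frac{G(-v,W)}{F_i(-v)F_j(W)}\Big)\dd W\\
&\qquad-\frac{\psi(-v)\psi(v)\,G(-v,v)}{F_i(-v)F_j(v)}\bigg\}.
\end{align*}
Let $\pi$ be a partition of $Z_1,W_1,\dots,Z_k,W_k$ into pairs. Order each pair, putting the $Z$-variable first in a mixed pair, and let $\sgn(\pi)$ be the corresponding sign in the expansion of a Pfaffian. Let $\mu_\pi$ be the product, over the pairs, of $\mu^{11}_{ij}$, $\mu^{12}_{ij}$ or $\mu^{22}_{ij}$, according to whether the pair has type $(Z,Z')$, $(Z,W)$ or $(W,W')$. By inspection, $\mu_\pi$ is supported on admissible configurations.

\begin{lemma}\label{lem:deform}
For $(t,a)$ near $(0,0)$,
\begin{equation}\label{eq:Ikdeformed}
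I_\bk=\frac{(-1)^k}{\prod_jk_j!^2}\sum_\pi\sgn(\pi)\int\cT\prod_{j=1}^rD_j\ \dd\mu_\pi .
\end{equation}
The same formula holds with each $D_j$ replaced by $k_j!\prod_{p\in\Lambda_j}\e w_p/(w_p-z_p)$.
\end{lemma}

\begin{proof}
Expand the Pfaffian in \eqref{eq:Iklog}, and treat the pairs of a given $\pi$ one at a time. The function $\cT\prod_jD_j$ is holomorphic in each $W_p$ throughout the admissible region. For small $a$, the functions $F_j$ have no zeros or poles there. The only zero of $b_\e$ in that region is $W=-v$, in the critical case. All the integrands are periodic, so moving a contour to the left adds the residues at the poles crossed.

A pair $(Z,Z')$ is left as it is. In a pair $(Z,W)$ we move $W$ to $\Real W=-R$. We cross $W=Z$ exactly when $i<j$, and we cross $W=-v$ in the critical case. This gives $\mu^{12}_{ij}$.

In a pair $(W,W')$ we first move $W$ to $\Real W=-R$. The pole $W=-W'$ lies further to the left, so only $W=-v$ can be crossed. We then move $W'$ to $\Real W'=-R$. In the double integral we cross $W'=-W$ and, in the critical case, $W'=-v$. In the residue at $W=-v$, the remaining integrand is
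$$-\frac{\psi(-v)\psi(W')\,G(-v,W')}{\sh(W'-v)F_i(-v)F_j(W')},$$
and we cross only the simple pole $W'=v$, including when $v=0$. This gives $\mu^{22}_{ij}$.

For the last claim, note that the integrand of \eqref{eq:Iklog} without $D_j$ is antisymmetric in the $W$-variables of level $j$. So $D_j$ may be replaced by $k_j!$ times its diagonal term before the contours are moved.
\end{proof}

\section{The half-quadrant six-vertex model}\label{sec:6v}

\begin{definition}[\cite{BBCW18,He24}]\label{def:6v}
Consider up-right paths on $\{(i,j):1\leq i\leq j\}$, with at most one path per edge and one path entering each row from the left. The vertices are sampled row by row, from left to right.

At a vertex with $i<j$ the number of paths is conserved. A single path arriving from the left goes straight with probability $\frac{1-a^2}{1-ta^2}$, and a single path arriving from below goes straight with probability $\frac{t(1-a^2)}{1-ta^2}$. Otherwise the path turns.

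At a vertex $(j,j)$, a path arriving from the left is absorbed with probability
$$\kappa=\frac{1-a^2}{(1+ca)(1-da)},$$
and otherwise turns up. If no path arrives, a new path is emitted upwards with probability $cd\kappa$.

The height $\hh(i,n)$ is the number of paths leaving the vertices $(1,n),\dots,(i,n)$ upwards.
\end{definition}

The next result is the matching between path strings and Hall-Littlewood processes proved in \cite[Section 2]{He24}. The case $c=d=1$ is due to \cite{BBCW18}. The parameters $(q,\nu,t)$ of \cite{He24} are our $(t,1/c,cd)$.

\begin{theorem}[\cite{He24}]\label{th:He}
The vector $(\hh(i,n))_{1\leq i\leq n}$ has the same law as $(\ell(\la^{(i)}))_{1\leq i\leq n}$ under the process of Definition \ref{def:HL}.
\end{theorem}

Both laws are power series in $a$ whose coefficients are polynomials in $t,c,d$, so the identity holds formally for all values of these parameters.

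\begin{proposition}\label{prop:convergent}
Under the assumptions of Section \ref{sec:control}, let $a\in[0,1)$ be such that the weights of Definition \ref{def:6v} are probabilities. Let $\chi_1,\dots,\chi_r$ have distribution function $\phi$, and be independent of each other and of the model. Then
\begin{equation}\label{eq:exact}
\PP\big(\hh(n-x_j,n)+\chi_j\leq L_j\text{ for }1\leq j\leq r\big)=\sum_\bk I_\bk ,
\end{equation}
where $I_\bk$ is given by either form of \eqref{eq:Ikdeformed}. The series converges absolutely.
\end{proposition}

\begin{proof}
Keep $\e,n,c,d,x_j,L_j$ fixed, and replace $(t,a)$ by a point $(t',a')$ in a thin connected complex neighbourhood $\mathcal U$ of $[0,t]\times[0,a]$. The left side of \eqref{eq:exact} is $\EE\prod_j\phi(L_j-\hh(n-x_j,n))$. It is a finite sum of products of vertex weights and values of $\phi$, so it is holomorphic in $\mathcal U$.

The measures $\mu^{11}_{ij},\mu^{12}_{ij},\mu^{22}_{ij}$ depend on $a'$ only through $F_j(z)$ with $|z|<1$, through $1/F_j(w)$ with $|w|>1$ or $w<0$, and through
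\begin{equation}\label{eq:merged}
\begin{aligned}
\frac{F_i(z)}{F_j(z)}&=(-z)^{L_i-L_j}\Big(\frac{1-a'/z}{1+a'}\Big)^{x_j-x_i}\qquad(i<j),\\
\frac1{F_i(w)F_j(1/w)}&=(-w)^{L_j-L_i}\Big(\frac{1-a'/w}{1+a'}\Big)^{x_i}\Big(\frac{1-a'w}{1+a'}\Big)^{x_j}.
\end{aligned}
\end{equation}
None of these has a pole for $a'\in[0,a]$. So, if $\mathcal U$ is thin enough, both forms of \eqref{eq:Ikdeformed} are holomorphic in $\mathcal U$, and therefore agree there. Moreover the integral of $\omega$ against the total variation of each pair measure is at most some $M<\infty$ on $\mathcal U$. There are $(2k-1)!!\leq(2k)^k$ partitions $\pi$, and $\prod_jk_j!\geq r^{-k}k!$. Thus \eqref{eq:master} gives
\begin{equation}\label{eq:summable}
|I_\bk|\leq(CM)^kk^{-5k/8}.
\end{equation}
The series converges uniformly on $\mathcal U$, and its sum is holomorphic. By Theorem \ref{th:He}, Proposition \ref{prop:series} and Lemma \ref{lem:deform}, the two sides of \eqref{eq:exact} have the same Taylor series at $(0,0)$. Hence they agree on $\mathcal U$.
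\end{proof}

\section{Fluctuations of the height function}\label{sec:fluct}

\subsection{The half-space Airy process}
Let $\varpi\in\R\cup\{+\infty\}$. Put $b(Z)=Z+\varpi$ if $\varpi$ is finite, and $b(Z)=1$ otherwise. Let $E_{u,s}(Z)=\exp(Z^3/3-uZ^2-sZ)$. For $u,u'>0$ and $s,s'\in\R$, abbreviate $E=E_{u,s}$ and $\tilde E=E_{u',s'}$. We define a skew-symmetric $2\times2$ kernel $\kernel^\varpi(u,s;u',s')$ by
\begin{align*}
\kernel^\varpi_{11}={}&\int_{(R)}\dd Z\int_{(R)}\dd Z'\,\frac{(Z-Z')\,b(Z)b(Z')}{4ZZ'(Z+Z')}E(Z)\tilde E(Z'),\\[4pt]
\kernel^\varpi_{12}={}&\int_{(R)}\dd Z\int_{(-R)}\dd W\,\frac{Z+W}{2Z(Z-W)}\frac{b(Z)E(Z)}{b(W)\tilde E(W)}-\one_{u<u'}\int_{(R)}\frac{E(Z)}{\tilde E(Z)}\dd Z\\
&+\bigg\{\int_{(R)}\frac{(Z-\varpi)E(Z)}{2Z\tilde E(-\varpi)}\dd Z\bigg\},\\[4pt]
\kernel^\varpi_{22}={}&\int_{(-R)}\int_{(-R)}\frac{W-W'}{W+W'}\frac{\dd W\,\dd W'}{b(W)b(W')E(W)\tilde E(W')}+\int_{(-R)}\frac{2W\,\dd W}{b(W)b(-W)E(W)\tilde E(-W)}\\
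&+\bigg\{\int_{(-R)}\Big(\frac1{E(W)\tilde E(-\varpi)}-\frac1{E(-\varpi)\tilde E(W)}\Big)\frac{\dd W}{W-\varpi}-\frac1{E(-\varpi)\tilde E(\varpi)}\bigg\}.
\end{align*}
Here the contours are whole vertical lines and $R>\max(u,u')$. The terms in braces are present only when $\varpi$ is finite, in which case we also require $R>|\varpi|$.

\begin{definition}\label{def:airy}
By \cite[Theorem 1.4]{DY25} for $\varpi\in\R$, and \cite[Theorems 1.13 and 1.16]{DSY26} for $\varpi=\infty$, there are random continuous functions $\mathcal A_1^\varpi\geq\mathcal A_2^\varpi\geq\cdots$ on $[0,\infty)$ with the following property. For $0<u_1<\dots<u_r$, the points $(u_j,\mathcal A_i^\varpi(u_j)-u_j^2)$ form a Pfaffian point process on $\{u_1,\dots,u_r\}\times\R$ with kernel $\kernel^\varpi$. The \emph{half-space Airy process} is the top curve $\mathcal A^\varpi=\mathcal A_1^\varpi$.
\end{definition}

\begin{remark}
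The kernels in \cite{DY25,DSY26}, which go back to \cite{BBCS18}, are written in other coordinates. Evaluate them at $(u,s+u^2;u',s'+u'^2)$, recentre the integration variables using
$$\tfrac13(Z-u)^3-(s+u^2)(Z-u)=\log E_{u,s}(Z)+\tfrac23u^3+su,$$
and straighten the contours. The result is $\kernel^\varpi$ multiplied on the left and on the right by $\mathrm{diag}(g,1/g)$, taken at $(u,s)$ and $(u',s')$ respectively. Here $g=2e^{2u^3/3+su}$ for finite $\varpi$ and $g=e^{2u^3/3+su}$ for $\varpi=\infty$. This does not change any Pfaffian. For the $22$ entry of \cite[Definition 1.2]{DY25}, one also substitutes $w\to-w$ in the third single integral, and moves the first and third single integrals to the line $\Real W=-R$. The three residues collected add up to the last term of $\kernel^\varpi_{22}$.
\end{remark}

\begin{theorem}\label{th:6v}
Under the hypotheses of Theorem \ref{th:B}, the convergence \eqref{eq:6vlimit} holds.
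\end{theorem}

\subsection{Proof of Theorem \ref{th:6v}}
Fix $s_1,\dots,s_r\in\R$ and choose integers $L_j$ with
\begin{equation}\label{eq:Lj}
\e\Big(L_j-\frac{a(2n-x_j)}{1+a}\Big)\to s_j .
\end{equation}
Take $R\geq u_r+1$, and also $R\geq|\varpi|+2$ if $\varpi$ is finite. For large $n$, Proposition \ref{prop:convergent} applies with the $\e$ of \eqref{eq:scaling}. We are in the critical case if $\varpi$ is finite, and in the pinned case otherwise. From now on $C$ and $\delta$ are positive constants independent of $n$ and $\bk$, and $n$ is large.

\begin{lemma}\label{lem:asymptotics}
Locally uniformly, $F_j\to E_{u_j,s_j}$ and $b_\e\to b$. Moreover, for $|y|\leq\pi/\e$, $Z=R+2i+\I y$ and $W=-R+\I y$,
\begin{gather}
|F_i(Z)|\leq Ce^{-\delta y^2},\qquad|F_j(W)|^{-1}\leq Ce^{-\delta y^2},\label{eq:decay1}\\
|F_i(Z)/F_j(Z)|\leq Ce^{-\delta y^2}\ \ (i<j),\qquad|F_i(W)F_j(-W)|^{-1}\leq Ce^{-\delta(u_i+u_j)y^2},\label{eq:decay2}\\
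|b_\e(Z)|\leq C\br Z,\qquad|b_\e(\pm W)|\geq\delta.\label{eq:decay3}
\end{gather}
\end{lemma}

\begin{proof}
Let $g(\zeta)=\log\frac{1+ae^\zeta}{1+a}$. With $\zeta=\e Z$ we have
$$\log F_j=-L_j\zeta+n\big(g(\zeta)-g(-\zeta)\big)-x_jg(\zeta).$$
Uniformly in $a\in[a_0,1]$,
$$g(\zeta)=\frac{a\zeta}{1+a}+\frac{a\zeta^2}{2(1+a)^2}+O(\zeta^3),\qquad g(\zeta)-g(-\zeta)=\frac{2a\zeta}{1+a}+\frac{a(1-a)\zeta^3}{3(1+a)^3}+O\big((1-a)\zeta^5\big).$$
The last remainder carries the factor $1-a$ because it is analytic in $a$ and vanishes at $a=1$. Since $n(1-a)=O(\e^{-3})$ and $x_j=O(\e^{-2})$, the limit of $F_j$ follows from \eqref{eq:scaling} and \eqref{eq:Lj}.

On a line $\sigma+\I y$, the quantities $|z-a|^2$ and $|1-az|^2$ are affine functions of $\cos(\e y)$ with slope $2a|z|$, and $|1-az|^2-|z-a|^2=(1-a^2)(1-|z|^2)$. Therefore
\begin{equation}\label{eq:derivative}
\frac{\partial\log|F_j|}{\partial\cos(\e y)}=\frac{a|z|}{|z-a|^2}\bigg(\frac{n(1-a^2)(1-|z|^2)}{|1-az|^2}-x_j\bigg).
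\end{equation}
The prefactor is at least $\delta$. If $\sigma\geq R$, then $|1-az|\leq1+a$, and the bracket is at least $\frac{2(1+a)^2}{a\e^2}(\sigma-u_j-o(1))\geq\e^{-2}$. If $\sigma=-R$, then $|1-az|\leq(1+a)|z|$, and the bracket is at most $-\e^{-2}$. Integrate \eqref{eq:derivative} from $y=0$, where $F_j$ has a nonzero limit, and use $1-\cos(\e y)\geq2\e^2y^2/\pi^2$. This proves \eqref{eq:decay1}. Likewise the derivatives of $\log|1-a/z|$ and $\log|1-az|$ with respect to $\cos(\e y)$ are at least $\delta$, so \eqref{eq:decay2} follows from \eqref{eq:merged}.

The factor $(1-dz)/(1+d)$ of $b_\e$ tends to $1$ locally uniformly, and its modulus is bounded above and below on our contours. In the critical case the other factor is $(1-e^{-\e(Z+v)})/\e$, and the claims follow from $v\to\varpi$ and $|v\pm R|\geq1$. In the pinned case it is $1+c(1+z)/(1-c)$, where $\e/(1-c)\leq\e+1/v\to0$. This gives the limit and the upper bound. For the lower bound, on the lines $\Real W=\pm R$ we have $|1+cw|\geq1-e^{-\e v/2}\geq(1-c)/2$.
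\end{proof}

The rest of the proof has three steps.

\medskip
\textit{Step (1): the series \eqref{eq:exact} has a limit.}
Parametrize each term of each pair measure by the imaginary parts of its integration variables. We have $|\sh(V)|\geq|\Real V|$, so every $\sh$ in a denominator has modulus at least $1$. Every $\sh(V)$ in a numerator has modulus at most $C|V|$. In the critical case $|\psi|^{\pm1}\leq C$ and $\psi\to1$.

By Lemma \ref{lem:asymptotics}, all the densities converge pointwise, as do the point masses. After multiplication by $\omega$, each density is bounded by a fixed polynomial times a fixed Gaussian in its integration variables. The one exception is the second term of $\mu^{22}_{11}$ when $u_1=0$. Its density is at most $C\br W$, but there $\omega(W,-W)\leq C\br W^{-9/4}$, so the product is again bounded by a fixed integrable function. In particular \eqref{eq:summable} holds with $M$ independent of $n$.

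For fixed $\bk$ and fixed values of the $Z_p$ and $W_p$, each $S^j_m$ tends to $0$, and $|S^j_m|\leq2ke^{|m|(R+2r)\e}$. Hence $\cT\to1$. Also
$$\frac{\e w_p}{w_p-z_q}=\frac{\e}{1-e^{-\e(Z_q-W_p)}}\to\frac1{Z_q-W_p}.$$
By \eqref{eq:master} and dominated convergence, each $I_\bk$ has a limit $I_\bk^\infty$, which depends only on $\varpi$, $u=(u_j)$ and $s=(s_j)$. By \eqref{eq:summable},
\begin{equation}\label{eq:limitP}
\PP\big(\hh(n-x_j,n)+\chi_j\leq L_j\text{ for }1\leq j\leq r\big)\to\mathcal P(u,s):=\sum_\bk I_\bk^\infty ,
\end{equation}
and the last series converges absolutely.

\medskip
\textit{Step (2): identification of the limit when $u_1>0$.}
Now all the densities have Gaussian bounds, so we may also pass to the limit in the second form of \eqref{eq:Ikdeformed}. Writing $\mu_\pi^\infty$ for the limiting measure, we get
$$I_\bk^\infty=\frac{(-1)^k}{\prod_jk_j!}\sum_\pi\sgn(\pi)\int\prod_{p=1}^k\frac1{Z_p-W_p}\,\dd\mu_\pi^\infty .$$
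On the support of $\mu_\pi^\infty$ we have $\Real(Z_p-W_p)\geq1$. We may therefore insert $\frac1{Z_p-W_p}=\int_0^\infty e^{-\xi_p(Z_p-W_p)}\dd\xi_p$ and exchange the integrals. The exponential replaces $s_{j(p)}$ by $s_{j(p)}+\xi_p$ in the functions $E$ attached to $Z_p$ and $W_p$. The integral against $\mu_\pi^\infty$ then factors over the pairs. Comparing the definitions term by term, the pair measures give $\kernel^\varpi_{11}$, $\kernel^\varpi_{12}$ and $\kernel^\varpi_{22}$; no pole is met when the $Z$-contours are moved to $\Real Z=R$. Summing over $\pi$ rebuilds the Pfaffian, and
$$\mathcal P(u,s)=\sum_{k\geq0}\frac{(-1)^k}{k!}\int_{\mathbb X^k}\Pf\big[\kernel^\varpi(\mathsf x_p;\mathsf x_q)\big]_{p,q=1}^k\,\dd\mathsf x_1\cdots\dd\mathsf x_k,\qquad\mathbb X=\bigcup_{j=1}^r\{u_j\}\times(s_j,\infty).$$
This is the absolutely convergent inclusion-exclusion series for the probability that the point process of Definition \ref{def:airy} has no point in $\mathbb X$. Thus
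\begin{equation}\label{eq:identified}
\mathcal P(u,s)=\PP\big(\mathcal A^\varpi(u_j)-u_j^2\leq s_j\text{ for }1\leq j\leq r\big).
\end{equation}

\medskip
\textit{Step (3): the case $u_1=0$, and removal of the shifts.}
The limit \eqref{eq:limitP} holds for every choice of sequences $x_j,L_j$ satisfying \eqref{eq:scaling} and \eqref{eq:Lj}, including when $u_1=0$. By a diagonal argument, $\mathcal P$ is therefore continuous on $\{0\leq u_1<\dots<u_r\}\times\R^r$. Let $u_1\downarrow0$ in \eqref{eq:identified}. Since $\mathcal A^\varpi$ has continuous paths, \eqref{eq:identified} holds for $u_1=0$ at every continuity point $s$ of its right side. By right continuity it holds for all $s$.

We have proved \eqref{eq:6vlimit} with $\hh(n-x_j,n)+\chi_j$ in place of $\hh(n-x_j,n)$. The law of $\chi_j$ does not depend on $n$, so $\e\chi_j\to0$ in probability, and the theorem follows.\qed

\section{Fluctuations of the current in half-line ASEP}\label{sec:ASEP}

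Given $\alpha>0$ and $\gamma\geq0$, define $\varrho$ by \eqref{eq:rho} and set
\begin{equation}\label{eq:cd}
c=\frac{1-\varrho}{\varrho},\qquad d=1-\frac{(1-t)\varrho}{\alpha}.
\end{equation}
Then \eqref{eq:rho} gives
\begin{equation}\label{eq:rates}
\alpha=\frac{1-t}{(1+c)(1-d)},\qquad\gamma=cd\,\alpha .
\end{equation}
Clearly $c\geq0$ and $d<1$. The two roots of \eqref{eq:rho} have product $\alpha/(1-t)$ and the larger one is at least $1$, so $d\geq0$.

The following degeneration is used in \cite{BBCW18,He24}. We recall the argument in order to fix the normalization.

\begin{lemma}\label{lem:toASEP}
Fix $T,\alpha,\gamma$, and take $c,d$ as in \eqref{eq:cd} and $a=1-T/(2n)$. As $n\to\infty$, the sequence $(n-x-\hh(n-x,n))_{x\geq0}$, extended by $0$ for $x\geq n$, converges in total variation to $(N(x,\tau))_{x\geq0}$, where $\tau=T/(1-t)$.
\end{lemma}

\begin{proof}
Say that site $y\in\{1,\dots,m\}$ is occupied at step $m$ if no path leaves the vertex $(m+1-y,m)$ upwards. Then $n-x-\hh(n-x,n)$ counts the occupied sites $y>x$ at step $n$. The configuration is a Markov chain on the countable set of finite subsets of $\Z_{>0}$, started from the empty set. It does not change during a step in which all paths turn.

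If the only exception in a row is one straight horizontal passage, a particle jumps right. One straight vertical passage gives a left jump. An absorption at the diagonal creates a particle at site $1$, and an emission removes one. By \eqref{eq:rates}, these events have probabilities $\tau/n$, $t\tau/n$, $\alpha\tau/n$ and $\gamma\tau/n$ respectively, up to $O(n^{-2})$. From a given configuration, all other changes have total probability $O(n^{-2})$. So the successive jumps and the rescaled holding times converge in law to those of ASEP, which does not explode. The law at step $n$ therefore converges pointwise, and hence in total variation.
\end{proof}

\begin{theorem}\label{th:ASEP}
Under the hypotheses of Theorem \ref{th:A}, $\cH_T$ converges in distribution to $u\mapsto\mathcal A^\varpi(u)-u^2$ in the space $C([0,\infty))$.
\end{theorem}

\begin{proof}
\textit{Step (1): finite-dimensional distributions.}
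Let $T\to\infty$ along any sequence. For each $T$ choose $n\geq T^3$ so large that the vertex weights are probabilities and the total variation distance in Lemma \ref{lem:toASEP} is at most $1/T$. Since $\alpha$ is bounded and $\liminf\varrho\geq1/2$, the parameter $d$ stays away from $1$. We have $\e\sim2^{4/3}T^{-1/3}$, and \eqref{eq:window} gives $-\e^{-1}\log c\to\varpi$. The integers $x_j=\lfloor2^{1/3}T^{2/3}u_j\rfloor$ satisfy \eqref{eq:scaling}. If $N=n-x_j-\hh(n-x_j,n)$, then
$$\hh(n-x_j,n)-\frac{a(2n-x_j)}{1+a}=\frac{n(1-a)-x_j}{1+a}-N=\frac T4-\frac{x_j}2-N+o(1).$$
Interpolation changes $\cH_T$ by $O(T^{-1/3})$. So Theorem \ref{th:6v} gives convergence of the finite-dimensional distributions of $\cH_T$.

\medskip
\textit{Step (2): a one-sided criterion for tightness.}
We compare with a stationary process, as is done for last passage percolation in \cite{CP15}. Because the finite-dimensional limit is already known, a comparison from one side is enough.

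Suppose that $\cH_T$ can be coupled with a process $\mathcal G_T$, tight in $C([0,\infty))$, so that $\cH_T-\mathcal G_T$ is monotone. On any interval $J=[u,u']$ we then have
$$\osc_J\cH_T\leq|\cH_T(u')-\cH_T(u)|+2\osc_J\mathcal G_T ,$$
where $\osc_J$ is the difference between the maximum and the minimum on $J$. Divide a compact interval into $l$ equal pieces $J$. By Step (1), the maximum over $J$ of the first term converges in law to the corresponding maximum for $\mathcal A^\varpi(u)-u^2$. This tends to $0$ as $l\to\infty$, by continuity of the paths. The maximum of the second term is controlled by the tightness of $\mathcal G_T$. Hence, for every $\eta>0$,
$$\lim_{l\to\infty}\limsup_{T\to\infty}\PP\big(\max_J\osc_J\cH_T>\eta\big)=0.$$
Together with the convergence of $\cH_T(0)$, this proves that $\cH_T$ is tight.

\medskip
\textit{Step (3): the comparison process.}
Let $\eta_y$ be the occupation variables at time $T/(1-t)$. By \eqref{eq:HT}, $\cH_T(u)-\cH_T(0)$ is the linear interpolation of
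\begin{equation}\label{eq:increments}
2^{4/3}T^{-1/3}\sum_{y=1}^x\big(\eta_y-\tfrac12\big),\qquad x=2^{1/3}T^{2/3}u .
\end{equation}

Suppose first that $\varpi$ is finite. The product Bernoulli measure of density $\varrho$ is stationary. Indeed, when the adjoint of the generator with respect to this measure is applied to $1$, the bulk terms telescope to $(1-t)(\varrho-\eta_1)$, and \eqref{eq:rho} says that the boundary terms cancel this. The basic coupling preserves the sitewise order \cite{Lig75}. So we may couple our process with a stationary one, $\eta'$, in such a way that $\eta_y\leq\eta'_y$ for all $y$. Let $\mathcal G_T$ be \eqref{eq:increments} with $\eta'$ in place of $\eta$. Then $\cH_T-\mathcal G_T$ is nonincreasing. By Donsker's theorem and \eqref{eq:window}, $\mathcal G_T$ converges to a Brownian motion with variance $2$ and drift $2\varpi$. Step (2) applies, and the theorem is proved for finite $\varpi$.

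Suppose now that $\varpi=\infty$. For large $T$ we have $\varrho>1/2$, which by \eqref{eq:rho} implies $\alpha>\alpha':=\gamma+(1-t)/2$. Let $\eta'$ be the initially empty ASEP with boundary rates $\alpha'$ and $\gamma$, and let $\mathcal G_T$ be its rescaled height function. Its reservoir density is exactly $1/2$, so $\mathcal G_T$ is tight by the case $\varpi=0$. Under the basic coupling $\eta'_y\leq\eta_y$ for all $y$, so $\cH_T-\mathcal G_T$ is nondecreasing. Step (2) applies again, which completes the proof.
\end{proof}

\begin{thebibliography}{BBCW18}

\bibitem[ACH24]{ACH24} A.~Aggarwal, I.~Corwin, and M.~Hegde. Scaling limit of the colored ASEP and stochastic six-vertex models. arXiv:2403.01341.

\bibitem[AH23]{AH23} A.~Aggarwal and J.~Huang. Strong characterization for the Airy line ensemble. arXiv:2308.11908.

\bibitem[BBCS18]{BBCS18} J.~Baik, G.~Barraquand, I.~Corwin, and T.~Suidan. Pfaffian Schur processes and last passage percolation in a half-quadrant. {\em Ann. Probab.}, 46(6):3015--3089, 2018. Corrected version: arXiv:1606.00525v5.

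\bibitem[BR01]{BR01} J.~Baik and E.~M. Rains. The asymptotics of monotone subsequences of involutions. {\em Duke Math. J.}, 109(2):205--281, 2001.

\bibitem[BBC20]{BBC20} G.~Barraquand, A.~Borodin, and I.~Corwin. Half-space Macdonald processes. {\em Forum Math. Pi}, 8, 2020.

\bibitem[BBCW18]{BBCW18} G.~Barraquand, A.~Borodin, I.~Corwin, and M.~Wheeler. Stochastic six-vertex model in a half-quadrant and half-line open asymmetric simple exclusion process. {\em Duke Math. J.}, 167(13):2457--2529, 2018.

\bibitem[BC24]{BC24} G.~Barraquand and I.~Corwin. Markov duality and Bethe ansatz formula for half-line open ASEP. {\em Probab. Math. Phys.}, 2024. arXiv:2212.07349.

\bibitem[BCD23]{BCD23} G.~Barraquand, I.~Corwin, and S.~Das. KPZ exponents for the half-space log-gamma polymer. arXiv:2310.10019.

\bibitem[BCGS16]{BCGS16} A.~Borodin, I.~Corwin, V.~Gorin, and S.~Shakirov. Observables of Macdonald processes. {\em Trans. Amer. Math. Soc.}, 368:1517--1558, 2016.

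\bibitem[BO00]{BO00} A.~Borodin and A.~Okounkov. A Fredholm determinant formula for Toeplitz determinants. {\em Integral Equations Operator Theory}, 37:386--396, 2000.

\bibitem[CP15]{CP15} E.~Cator and L.~P.~R. Pimentel. On the local fluctuations of last-passage percolation models. {\em Stochastic Process. Appl.}, 125:538--551, 2015.

\bibitem[DDY26]{DDY26} S.~Das, E.~Dimitrov, and Z.~Yang. Pinning in non-critical half-space geometric last passage percolation. arXiv:2603.24616.

\bibitem[DZ26]{DZ26} D.~Dauvergne and L.~Zhang. The directed landscape in half-space. arXiv:2604.10020.

\bibitem[Dim20]{Dim20} E.~Dimitrov. Two-point convergence of the stochastic six-vertex model to the Airy process. arXiv:2006.15934.

\bibitem[DSY26]{DSY26} E.~Dimitrov, C.~Serio, and Z.~Yang. The pinned half-space Airy line ensemble. arXiv:2601.04546.

\bibitem[DY25]{DY25} E.~Dimitrov and Z.~Yang. Half-space Airy line ensembles. arXiv:2505.01798.

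\bibitem[GC79]{GC79} J.~S. Geronimo and K.~M. Case. Scattering theory and polynomials orthogonal on the unit circle. {\em J. Math. Phys.}, 20:299--310, 1979.

\bibitem[He24]{He24} J.~He. Boundary current fluctuations for the half-space ASEP and six-vertex model. {\em Proc. Lond. Math. Soc.}, 2024. arXiv:2303.16335.

\bibitem[HW23]{HW23} J.~He and M.~Wheeler. Periodic $q$-Whittaker and Hall-Littlewood processes. arXiv:2310.03527.

\bibitem[IMS21]{IMS21} T.~Imamura, M.~Mucciconi, and T.~Sasamoto. Skew RSK dynamics: Greene invariants, affine crystals and applications to $q$-Whittaker polynomials. arXiv:2106.11922.

\bibitem[IMS22]{IMS22} T.~Imamura, M.~Mucciconi, and T.~Sasamoto. Solvable models in the KPZ class: approach through periodic and free boundary Schur measures. arXiv:2204.08420.

\bibitem[Lig75]{Lig75} T.~M. Liggett. Ergodic theorems for the asymmetric simple exclusion process. {\em Trans. Amer. Math. Soc.}, 213:237--261, 1975.

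\bibitem[Mac95]{Mac95} I.~G. Macdonald. {\em Symmetric functions and Hall polynomials}. Second edition, Clarendon Press, Oxford, 1995.

\bibitem[SI04]{SI04} T.~Sasamoto and T.~Imamura. Fluctuations of the one-dimensional polynuclear growth model in half-space. {\em J. Stat. Phys.}, 115:749--803, 2004.

\bibitem[Zha24]{Zha24} X.~Zhang. TASEP in half-space. arXiv:2409.09974.

\end{thebibliography}

\end{document}
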